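# Mating the Mandelbrot set with a Siegel Julia set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of quadratic rational maps with a fixed Siegel disk of given bounded type is obtained by gluing the Mandelbrot set to the drops of the Siegel quadratic polynomial. Its non-capture locus, completed at infinity, is homeomorphic to the Mandelbrot set with an explicit countable family of pairs identified. Local connectivity of the Mandelbrot set is not assumed.

## 1. Introduction

### 1.1. The Siegel polynomial and the Siegel slice

Fix an irrational $\theta$ of bounded type. Put $\lambda=e^{2\pi i\theta}$, $P_\theta(z)=\lambda z+z^2$ and $P_c(z)=z^2+c$. The Siegel disk $\Delta$ of $P_\theta$ is a quasi-disk with the critical point $\omega$ on its boundary, and $J(P_\theta)$ is locally connected [Pet96]. The other bounded Fatou components are the *drops*. Set
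$$T_n=P_\theta^{-n}(\overline\Delta),\qquad T=\bigcup_n T_n .$$
The *generation* of a drop, or of a point of $T$, is the least $n$ for which it lies in $T_n$. Each drop is attached at its *root* to $\Delta$ or to a drop of lower generation.

Let $z(t)$ be the landing point of the external ray of $P_\theta$ of angle $-t$, and let $E=\{t:z(t)\in T\}$. Two distinct angles $s,s'$ form a *Siegel pair* if $z(s)=z(s')$. There is one such pair for each root, and there are no others.

Every quadratic rational map with a fixed point of multiplier $\lambda$ is conjugate to
$$f_a(z)=\lambda^{-1}(z+a+1/z),$$
with $a\in\mathbb C$ determined up to sign. This map has a Siegel disk $\Delta_a$ centered at $\infty$. At least one of the critical points $\pm1$ lies on $\partial\Delta_a$ [Zha11], and changing the sign of $a$ exchanges them. We define the *Siegel slice* by
$$\mathcal D=\{a:1\in\partial\Delta_a\}\cup\{\infty\},$$
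and we put $\Gamma=\{a:\pm1\in\partial\Delta_a\}$ and $v_a=f_a(-1)$. Milnor's curve $\mathrm{Per}_1(\lambda)$ is $\mathcal D\setminus\{\infty\}$ with $a$ and $-a$ identified along $\Gamma$.

### 1.2. Parameter mating: Definitions and the main result

Let $M$ be the Mandelbrot set. Our starting point is the following theorem.

**Theorem 1.1** (Fu–Zhang [FZ24]). *If $P_c$ is postcritically finite, then $P_\theta$ and $P_c$ are mateable. That is, their formal mating is semi-conjugate to a rational map by a uniform limit of orientation-preserving homeomorphisms, which is conformal inside both filled Julia sets and whose fibers are the ray-equivalence classes.*

Write this rational map as $f_{a_c}$ with $a_c\in\mathcal D$. The correspondence $c\mapsto a_c$ is defined on a countable set. We show that it extends continuously to $M$ and that the extension describes the whole slice.

**Main Theorem.** *The slice $\mathcal D$ is a closed topological disk bounded by $\Gamma\cup\{\infty\}$. There is an injection $\Phi:T\setminus\Delta\to\mathcal D$, continuous on each $T_n\setminus\Delta$ and conformal on drops, and there is a continuous map $\Psi:M\to\mathcal D$, with the following properties.*

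*(a) $\Psi(M)$ is the complement of the $\Phi$-images of the drops. It consists of $\infty$ and all $a\in\mathcal D$ for which the orbit of $-1$ never enters $\Delta_a$.*

*(b) For $s\in E$, the parameter ray of $M$ of angle $s$ lands at a point $c(s)$, and $\Psi(c(s))=\Phi(z(s))$.*

*(c) Two distinct points of $M$ have the same image if and only if they are $c(s)$ and $c(s')$ for a Siegel pair $s,s'$.*

*(d) $\Psi$ is conformal on the interior of $M$, and $\Psi(c)=a_c$ whenever $P_c$ is postcritically finite.*

**Corollary 1.2.** *The parameters for which $-1$ is attracted to a cycle or enters $\Delta_a$ are dense in $\mathcal D$ if and only if hyperbolicity is dense among quadratic polynomials.*

The usual definition of mating needs both sets to be locally connected. Under that hypothesis the theorem takes its familiar form.

**Corollary 1.3.** *If $M$ is locally connected, then $\Phi$ and $\Psi$ induce a homeomorphism*
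$$\big((K(P_\theta)\setminus\Delta)\sqcup M\big)\big/\big(z(t)\sim c(t),\ t\in\mathbb R/\mathbb Z\big)\longrightarrow\mathcal D .$$

The maps $f_a$ have no basin of infinity, so neither the landing theorems for rays nor the Yoccoz inequality apply. Moreover, the free critical orbit may accumulate on $\partial\Delta_a$. We use two new tools. The first is the estimate
$$(\operatorname{diam}B)^2\le C\log(N+1)\operatorname{area}B$$
for drops of generation $N$, which needs no assumption on recurrence (Lemma 3.1). The second is a Green function argument that gives rigidity along $\Gamma$ (Case 3 of Proposition 5.4).

### 1.3. Statement of some known results

Bounded type Siegel polynomials were mated with one another in [YZ01], with the Basilica in [Yan15], and with parabolic polynomials in [FY23]. Like Theorem 1.1, these results concern individual maps.

The closest results on whole slices are the following.

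- Dudko [Dud11] described the quadratic rational maps with a superattracting $2$-cycle as a mating of $M$ with the Basilica lamination, following work of Luo and of Aspenberg and Yampolsky [AY09].
- Petersen and Roesch [PR21] proved that the connectedness locus of $\mathrm{Per}_1(1)$ is homeomorphic to $M$.
- J. Yang and R. Zhang [YZ24] modeled the non-renormalizable cubic polynomials with a bounded type Siegel disk. J. Yang [Yan23] proved local connectivity at bounded type Siegel boundaries of polynomials, which is the polynomial counterpart of our Case 3. In these settings external rays are available.

For our slice, G. Zhang [Zha08] proved that $\Gamma\cup\{\infty\}$ is a Jordan curve. See also [WY23] on capture components. We reprove what we need of this in Section 2.

We use freely the theory of rational rays, wakes and tuning for $M$ [Mil00a], Yoccoz's theorems [Hub93, Mil00b], straightening [DH85], and the $\lambda$-lemma with Słodkowski's extension. The transfer of annuli to parameter space is due to Yoccoz and Shishikura; see [Roe00].

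We also use the standard description of $\mathcal C=\{t:z(t)\in\partial\Delta\}$ [BS94]. It is a Cantor set, minimal under every iterate of doubling. It contains the angle $\tau$ with $z(\tau)=P_\theta(\omega)$. The parameter ray of angle $\tau$ lands on the main cardioid at multiplier $\bar\lambda$, and every other angle of $E$ lies in a $p/q$-wake. By minimality:

$(*)$ A closed set of angles that is invariant under an iterate of doubling and omits $\tau$ is disjoint from $E$.

## 2. The parameter drops

**Theorem 2.1** ([Zha11]). *There is $K=K(\theta)$ such that every $\partial\Delta_a$ is a $K$-quasi-circle through a critical point.*

**Theorem 2.2** ([Zha22]). *Let $f,g$ be rational maps with fixed Siegel disks of rotation number $\theta$, all of whose critical orbits meet the closed Siegel disk. Suppose $\psi_1\circ f=g\circ\psi_2$, where $\psi_1,\psi_2$ are homeomorphisms that are equal and conformal on the Siegel disk and isotopic rel its closure and the postcritical set. Then $f$ and $g$ are Möbius conjugate.*

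For finite $a\in\mathcal D$, let $\varphi_a:\overline{\mathbb D}\to\overline{\Delta_a}$ be the linearizing map with $\varphi_a(1)=1$. By Theorem 2.1 these maps have uniformly quasiconformal extensions. Any limit of them is a linearizing map with a critical point on the boundary of its image, so that image is the whole Siegel disk. Hence $\mathcal D$ is closed and $\varphi_a$ is continuous in $a$. On the open set $\mathcal D^\circ=\mathcal D\setminus(\Gamma\cup\{\infty\})$ it is holomorphic in $a$, because $\varphi_a(\lambda^n)=f_a^n(1)$.

Let $h_a:\overline\Delta\to\overline{\Delta_a}$ be the conformal conjugacy sending $\omega$ to $1$. A *subtree* is a connected, forward invariant union $G$ of $\overline\Delta$ and closed drops. Suppose $h_a$ has been extended to an embedding of $G\cap T_n$ that conjugates $P_\theta$ to $f_a$ and omits $v_a$. The preimage of its image then consists of two copies glued at $1$. So $h_a$ extends uniquely to $P_\theta^{-1}(G\cap T_n)$.

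Put $\mathcal T_n=\{a\in\mathcal D\setminus\{\infty\}:f_a^n(v_a)\in\overline{\Delta_a}\}$. The parameters in $\mathcal T=\bigcup\mathcal T_n$ are called *captured*. For these, the postcritical set lies in $\overline{\Delta_a}$ up to a finite set, so every cycle other than $\infty$ is repelling.

The map $h_a$ is defined on $T_n$ when $a\notin\mathcal T_{n-1}$. The *address* of $a\in\mathcal T_n\setminus\mathcal T_{n-1}$ is $h_a^{-1}(v_a)$. Since $-1$ is the only preimage of $v_a$, we have $\mathcal T_0=\Gamma$, and no address lies in $\Delta$ or equals $P_\theta(\omega)$. We give $\infty$ the address $P_\theta(\omega)$.

**Lemma 2.3.** *As $a\to\infty$ in $\Gamma$, the address tends to $P_\theta(\omega)$. If a subtree $G$ has only finitely many drops attached to $\Delta$, then the parameters with address in $G\setminus\overline\Delta$ form a bounded set.*

*Proof.* In the coordinate $w=z/a$, the map is $\lambda^{-1}(w+1+1/(a^2w))$. Away from $0$ it tends to the rotation $R(w)=(w+1)/\lambda$. Both critical points tend to $0$ and both critical values tend to $R(0)$. By Theorem 2.1, $\varphi_a/a$ converges uniformly to the Möbius map sending $\lambda^j$ to $R^j(0)$. This proves the first assertion. It also shows that the drop of generation one shrinks to $0$.

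Suppose that $G$ is attached to $\Delta$ only at preimages of $\omega$ of order at most $k_0$. Let $N_k$ be the disk of radius $(k+1)\varepsilon$ about $R^{-k}(0)$, with $\varepsilon$ small. For $k\le k_0$ and large $a$, the disk $N_k$ omits the critical values. One of its two preimages lies in $N_{k+1}$ and the other in $N_0$. By induction on the generation, $h_a(G\setminus\overline\Delta)$ lies in $N_0\cup\dots\cup N_{k_0}$, so it omits $v_a$. ∎

**Proposition 2.4.** *The address is a homeomorphism $\mathcal T_n\cup\{\infty\}\to T_n\setminus\Delta$. Its inverse $\Phi$ is conformal on drops and extends to an orientation-preserving homeomorphism $\widehat{\mathbb C}\setminus\Delta\to\mathcal D$.*

*Proof.* **Step 1: injectivity.** Let $a,a'$ have the same address, of generation $n$. Extend $h_{a'}\circ h_a^{-1}$ from $h_a(T_n)$ to a homeomorphism $\psi_1$ of the sphere. It matches the critical values, so it has a lift $\psi_2$ that agrees with it on $h_a(T_n)$. The complement of this set is a disk, so Theorem 2.2 applies and gives $a'=\pm a$.

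If $a'=-a$, then $a\in\Gamma$. Changing the sign of $a$ reverses the conformal angle between the critical points, so this angle is $1/2$. The odd map $f_0$ has the same angle, and therefore $a=0$.

**Step 2: open drops.** By induction, the rational function $a\mapsto f_a^{n-1}(v_a)$ has degree $2^{n-1}$ and a simple pole at $\infty$. Its zeros are the parameters whose address is the center of a drop of generation $n$. Over an open drop the address is holomorphic and injective, so these zeros are simple. There are $2^{n-1}$ drops of generation $n$, so every center occurs. By Lemma 2.3 the address is proper over each drop, hence onto.

**Step 3: boundaries.** Let $B$ have generation $n$. Suppose $a_k\to a$, where the addresses $y_k\in\overline B$ have generation $n$ and tend to $y$. Lemma 2.3 shows that $a$ is finite. We claim that $a$ has address $y$. This is clear if $a\notin\mathcal T_{n-1}$.

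Otherwise let $y'$ be the address of $a$. The point $f_a^{n-1}(v_a)$ lies in the closures of both components of $f_a^{-1}(\Delta_a)$, so it is critical. It equals $1$, because $-1$ is not periodic. Thus $y'$ is the root of a drop $B'$ of generation $n$, and $f_a^{n-1}$ is univalent near $v_a$.

Join $f_{a_k}^{n-1}(v_{a_k})$ to $1$ by a short arc in the closed drop of generation one. Its local pullback joins $v_{a_k}$ to $h_{a_k}(y')$, so $B=B'$. Since $P_\theta^n(y)=P_\theta^n(y')$, we get $y=y'$.

Hence $\Phi$ is defined and continuous on each closed drop. Roots are dense in $\partial\Delta$, and the address is continuous on the compact set $\Gamma\cup\{\infty\}$. So it maps this set homeomorphically onto $\partial\Delta$. The complement of this Jordan curve is the disjoint union of the open sets $\pm\mathcal D^\circ$, so $\mathcal D$ is a closed disk.

**Step 4: orientation.** Traverse $\partial\mathcal D$ positively, with a small detour around $\infty$. Then $v_a=(a-2)/\lambda$ winds once around $0$, since $2\in\mathcal D^\circ$.

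On $\Gamma$ write $v_a=\varphi_a(\zeta(a))$, and slide this point radially toward the center of $\Delta_a$. The homotopy avoids $0$, and it extends over the detour by the proof of Lemma 2.3. Near the center, $\varphi_a(\zeta)\sim\kappa(a)/\zeta$, where $\kappa$ has no zeros. So $\zeta(a)$ has degree $-1$, as required. ∎

The lifting procedure now gives the following fact.

$(**)$ If $G$ is a subtree, then $h_a$ is a holomorphic motion of $P_\theta^{-1}(G)$ over any domain in $\mathcal D^\circ$ disjoint from $\Phi(G\setminus\Delta)$.

## 3. The shape of drops and the landing of chains

### 3.1. Diameter and area

**Lemma 3.1.** *Let $a$ range over a bounded subset of $\mathcal D$. There is a constant $C$ such that every component $B\ne\Delta_a$ of $f_a^{-N}(\Delta_a)$ on which $f_a^N$ is univalent satisfies*
$$(\operatorname{diam}B)^2\le C\log(N+1)\operatorname{area}B.$$

*Proof.* Write $f=f_a$ and $\varphi=\varphi_a$. We may assume that $N$ is large. All pullbacks below avoid a fixed neighborhood of $\infty$, and we use the Euclidean metric. Near the unit circle, $\varphi$ and its inverse are uniformly Hölder with some exponent $1/\beta$. Since $\theta$ has bounded type, every orbit $(x_j)$ in $\partial\Delta_a$ satisfies
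$$|x_j-x_k|\ge c|j-k|^{-\beta}\qquad(j\ne k).\tag{3.1}$$

**Step 1: $|(f^n)'|$ grows at most polynomially on $\partial\Delta_a$.** Let $x_0=\varphi(\zeta)$ and $y_0=\varphi((1-\rho)\zeta)$, where $\rho^{1/\beta}=\varepsilon n^{-\beta-1}$ and $\varepsilon$ is a small constant. Then
$$|x_j-y_j|\le C\rho^{1/\beta},\qquad \operatorname{dist}(y_j,\partial\Delta_a)\ge c\rho^\beta.$$
Koebe's theorem gives $|(f^n)'(y_0)|\le C\rho^{-\beta}$.

By (3.1), all but at most two of $x_0,\dots,x_{n-1}$ are at distance at least $cn^{-\beta}/2$ from $\pm1$. For these, $|f'(x_j)/f'(y_j)|\le1+C/n$. For the two exceptions the ratio is at most $C\rho^{-\beta}$. Hence $|(f^n)'(x_0)|\le C\rho^{-3\beta}$.

**Step 2: polynomially small disks pull back with bounded degree.** Let $L\ge1$ bound $|(f^n)'|$ on $\partial\Delta_a$ for $n\le N$. As long as $\delta_j=f^j(z)-x_j$ is small, it satisfies $\delta_{j+1}=f'(x_j)\delta_j+O(\delta_j^2)$. Therefore
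$$|\delta_n|\le L|\delta_0|+CL\sum_{j<n}|\delta_j|^2.$$
By induction, $|\delta_n|\le2L|\delta_0|$ for $n\le N$, provided $|\delta_0|\le(4CNL^2)^{-1}$. By Step 1 and (3.1), there is $A$ such that $D=D(x_0,N^{-A})$ is disjoint from $f^j(D)$ for $1\le j\le N$.

So in any sequence of $N$ successive pullbacks of $D$, each critical point occurs at most once, and the total degree is at most $4$. The pullbacks are simply connected unless one of them contains both critical values. That pullback is then univalent over $D$. After shrinking $D$ by a fixed factor, Koebe's theorem makes its diameter less than $4=|f(1)-f(-1)|$. Let $r\asymp N^{-A}$ be the new radius. All pullbacks are now simply connected.

**Step 3: the estimate.** Let $\psi=(f^N|_B)^{-1}\circ\varphi$. Since $\varphi$ is quasiconformal, we can choose $s<1$ with $\varphi([s,1]\zeta)\subset D(x_0,r/2)$ and $\operatorname{dist}(\varphi(s\zeta),\partial\Delta_a)\ge cr$. Then $\log\frac1{1-s}\le C\log N$. The Cauchy–Schwarz inequality and the sub-mean value property of $|\psi'|^2$ give
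$$\Big(\int_0^s|\psi'(t\zeta)|\,dt\Big)^2\le\int_0^s\frac{dt}{1-t}\int_0^s(1-t)|\psi'(t\zeta)|^2dt\le C\log N\operatorname{area}B.$$

Let $U$ be the pullback of $D(x_0,r)$ containing the remaining arc $\psi([s,1)\zeta)$. The degree is at most $4$, so this arc has bounded hyperbolic diameter in $U$. By the Schwarz lemma, a hyperbolic ball of $U$ of definite radius about $\psi(s\zeta)$ is mapped into $\Delta_a$, and so lies in $B$. By Koebe's theorem the arc has diameter at most $C\sqrt{\operatorname{area}B}$. As $\zeta$ was arbitrary, the lemma follows. ∎

### 3.2. Two landing lemmas

For rational $t$, there is a unique sequence of drops converging to $z(t)$ in which the first is attached to $\Delta$ and each later one to its predecessor. The union $\gamma(t)$ of their closures is the *chain* of angle $t$. We write $\gamma_a(t)=h_a(\gamma(t))$ when this is defined, and we call $\Phi(\gamma(t))$ the *parameter chain*. A chain *lands* if its drops converge to a point.

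We also use the classical shrinking lemma [LM97]: if a disk is not contained in a rotation domain, then along pullbacks of bounded degree its compact subsets shrink uniformly.

**Lemma 3.2.** *If $t$ has period $p$, its parameter chain lands at a parabolic parameter $a(t)\in\mathcal D^\circ$. Moreover, $p$ is the least $\ell$ for which $f_{a(t)}^\ell$ has a multiple fixed point.*

*Proof.* The map $P_\theta^p$ shifts $\gamma(t)$ by a fixed number of drops. Group the drops into consecutive blocks of that length.

Let $a_n$ go to the end of the parameter chain. By Lemma 2.3 we may assume that $a_n\to a\in\mathbb C$, and that for each $k$ the $h_{a_n}$-image of the $k$-th block converges to a continuum $L_k$. With $F=f_a^p$ we have $F(L_{k+1})=L_k$ and $L_k\cap L_{k+1}\ne\emptyset$. The $L_k$ are non-degenerate, and they avoid a neighborhood of $\infty$ and of every attracting cycle. By Lemma 3.1, every open disk $D$ satisfies
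$$\sum_{L_k\subset D}\frac{(\operatorname{diam}L_k)^2}{\log(k+1)}\le C\operatorname{area}D.\tag{3.2}$$

Suppose that all fixed points of $F$ are simple. For large $K$, (3.2) gives $k\in[K,2K]$ with $\operatorname{diam}L_k\le C\varepsilon$, where $\varepsilon=\sqrt{(\log K)/K}$. A point of $L_k\cap L_{k+1}$ is moved by $F$ by at most $C\varepsilon$. So there is a fixed point $w$ with
$$r:=\max_{z\in L_k}|z-w|\le C'\varepsilon.$$
The following blocks are the images of $L_k$ under the local inverse of $F$, as long as they stay near $w$.

If $w$ is neutral, then the next $K^{1/3}$ blocks stay in $D(w,2r)$, because $K^{1/3}r\to0$. The multiplier is not $1$, so any two consecutive blocks among them have total diameter at least $cr$. Now (3.2) gives $K^{1/3}\le C\log K$, which is false for large $K$.

So some repelling $w$ occurs for arbitrarily large $K$. For large $n$, the rest of the chain of $f_{a_n}$ is then trapped in an arbitrarily small neighborhood of $w$. This includes the point $v_{a_n}$. Hence $v_a=w$, which is impossible since a periodic critical value is superattracting.

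Therefore $F$ has a multiple fixed point. Only finitely many parameters have this property, and the limit set of the parameter chain is connected. So the chain lands.

At $a=a(t)$, the orbit of $-1$ converges to the unique parabolic cycle. Closed drops that do not touch $\Delta_a$ are disjoint from the postcritical set. By the shrinking lemma, $\gamma_a(t)$ lands at a fixed point of $F$. The trapping argument shows that this point is not repelling, so by the snail lemma it is parabolic with $F'=1$. Thus $\ell\mid p$. Conversely, $f_a^\ell$ preserves each repelling petal and the linear order of the chains in it. It therefore fixes these chains, and $p\mid\ell$. ∎

The next lemma is the analogue of Douady's landing theorem. Its length-area argument in the linearizing coordinate is in the spirit of Eremenko and Levin [EL89].

**Lemma 3.3.** *If $a\in\mathcal D^\circ\setminus\mathcal T$, then a periodic chain lands at every repelling periodic point $w$ of $f_a$.*

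*Proof.* Let $F$ be the return map at $w$, and let $\zeta$ be a linearizing coordinate in which $F(\zeta)=\rho\zeta$. We may assume that $\zeta$ is defined for $|\zeta|\le|\rho|$, on a set disjoint from $\overline{\Delta_a}$. Put $D=\{|\zeta|<1\}$ and $g(\zeta)=\zeta/\rho$.

Suppose a closed drop $B$ of generation at most $N$ meets $\{|\zeta|<|\rho|^{-j}\}$ and is not contained in $D$. Then $B,F(B),\dots,F^{j-1}(B)$ are distinct drops of definite diameter. Lemma 3.1 gives $j\le C\log N$.

Now let $B\subset D$ have generation at most $N$, and put $e(B)=\log(\max_B|\zeta|/\min_B|\zeta|)$. Applying the previous bound to the first image of $B$ that leaves $D$ gives $e(B)\le C\log N$. Let $\sigma(B)$ be the area of $B$ in the metric $|d\zeta/\zeta|$. Lemma 3.1 also gives $\min(1,e(B))^2\le C\sigma(B)\log N$. Hence
$$e(B)^2\le C\sigma(B)\log^3N.\tag{3.3}$$

Choose $z\in D$ in a drop. For large $K$, the point $g^K(z)$ lies in a drop contained in $D$, of generation $N\le CK$. Consider the path of drops from $\Delta_a$ to this drop, and let $\Sigma$ be its maximal terminal part contained in $D$. It has at most $N$ drops and reaches $|\zeta|\ge|\rho|^{-C\log N}$. So $\sum_\Sigma e(B)\ge cK$.

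If no two drops of $\Sigma$ are related by an iterate of $g$, they embed disjointly in the quotient torus. Then $\sum_\Sigma\sigma(B)\le C$, and (3.3) gives $cK\le C\sqrt{K\log^3K}$. This is false for large $K$.

So $\Sigma$ contains two drops $B$ and $g^j(B)$. The part of $\Sigma$ between them and its images under the iterates of $g^j$ form the tail of a periodic chain landing at $w$. ∎

## 4. Wakes and hyperbolic components

For rational $t$, only one ray of $P_\theta$ lands at $z(t)$. So Theorem 1.1 has the following consequence. At $a_c$ all rational chains land, and two of them land together exactly when the rays of $P_c$ with the same angles do. If $c$ is a Misiurewicz point, the chains landing at $v_{a_c}$ have the angles of the parameter rays landing at $c$.

**Lemma 4.1.** *Let $s$ be strictly preperiodic and $a_0\notin\mathcal T$. Suppose that $\gamma_{a_0}(s)$ lands at $v_{a_0}$ and that $v_{a_0}$ eventually maps to a repelling cycle. Then the parameter chain of angle $s$ lands at $a_0$.*

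*Proof.* By Lemma 3.2 and $(**)$, the periodic chains in the orbit of $s$ move holomorphically near $a_0$. The closures of the chains $\gamma_{a_0}(2^js)$, $j\ge1$, omit $v_{a_0}$. So $\gamma_a(s)$ and its landing point $y(a)$ also move holomorphically.

The function $v_a-y(a)$ has an isolated zero at $a_0$. By Rouché's theorem, for every $x$ far out in $\gamma(s)$ the equation $v_a=h_a(x)$ has a solution near $a_0$. This solution has address $x$, so it is $\Phi(x)$. ∎

Let $\mathcal O$ be a finite forward invariant set of rational angles. A *face* is a component of $\mathcal D^\circ$ minus the closed parameter chains with angles in $\mathcal O$. Each face is adjacent to at least one complementary interval of $\mathcal O$. By Lemma 4.1, it contains $a_c$ for all but finitely many Misiurewicz points $c$ with an angle in that interval.

By $(**)$ and the $\lambda$-lemma, the chains of $\mathcal O$ land throughout the face, in the same pattern as the rays of these $P_c$. Their periodic landing points stay in the Julia set, so they are repelling by the minimum principle.

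**Proposition 4.2.** *(a) Suppose that the rational parameter rays $t<t'$ of $M$ land together. Then the parameter chains $t,t'$ land together and cut off a bounded Jordan domain, the wake $W(t,t')$. For $a\in W(t,t')$, the chains $\gamma_a(t),\gamma_a(t')$ land together, and the corresponding dynamical wake $S_a(t,t')$ contains $v_a$.*

*(b) If $P_c$ is postcritically finite, then $a_c$ and $c$ lie in corresponding periodic wakes. Suppose that $a\notin\mathcal T$ lies in exactly these wakes and is not the landing point of a periodic parameter chain. Then the periodic chains of $f_a$ land at repelling points, in the same pattern as the rays of $P_c$.*

*Proof.* Let $\mathcal O$ be the union of the orbits of $t$ and $t'$. It is disjoint from $(t,t')$. For preperiodic angles, the parameter chains land together by Lemma 4.1.

For periodic angles, the rays $t,t'$ of a Misiurewicz polynomial land together exactly when the polynomial lies in their wake. So the face adjacent to $(t,t')$ is adjacent to no other interval. This forces the two parameter chains to land together.

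In both cases $W(t,t')$ is a face, and it is bounded because $\tau\notin(t,t')$. Over this face $v_a$ never meets the boundary of $S_a(t,t')$. Comparison with a Misiurewicz mating completes (a).

The same argument shows that, off the parameter chains, a periodic pair $t,t'$ lands together exactly in $W(t,t')$. This gives the first assertion of (b). For the second, let $\mathcal O$ consist of all angles of period at most $N$. The face containing $a$ contains some Misiurewicz mating $a_{c'}$. The parameters $c$ and $c'$ lie in the same wakes of period at most $N$, so their rays of these periods land in the same pattern. ∎

Let $H$ be a hyperbolic component of $M$ with period $m$ and center $c_H$. Let $H^*$ be the component containing $a_{c_H}$ of the set of parameters for which $-1$ is attracted to a cycle. Denote by $W_H$ the wake in $\mathcal D$ corresponding to the root of $H$; for the main cardioid put $W_H=\mathcal D^\circ$. Denote by $W_{H,\nu}$ the subwake of rational internal angle $\nu\ne0$.

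**Proposition 4.3.** *(a) Every parameter in $\mathcal D$ with $-1$ periodic is some $a_{c_H}$. The multiplier maps $H^*$ conformally onto $\mathbb D$ and extends to a homeomorphism of the closures. Let $b(\nu)$ be the point with multiplier $e^{2\pi i\nu}$.*

*(b) The chains bounding $W_{H,\nu}$ land at $b(\nu)$, and those corresponding to the root of $H$ land at $b(0)$.*

*(c) Every non-captured point of $\overline{W_H}$ lies in $\overline{H^*}$ or in a subwake.*

*(d) If distinct rationals $\nu_n$ tend to $\nu$, then $\overline{W_{H,\nu_n}}$ shrinks to $b(\nu)$.*

*Proof.* (a) The equation $f_a^m(-1)=-1$ has degree $2^{m-1}$. The $2^{m-1}$ centers of $M$ of period dividing $m$ give solutions, which are distinct by Proposition 4.2(b). So these are all the solutions, and they are simple.

For $m\ge2$, the component $H^*$ lies in a wake and is bounded. The multiplier is therefore proper, with a single simple zero. Its inverse is algebraic and extends continuously to the circle. The extension is injective because $f_a$ has at most one non-repelling cycle besides $\infty$.

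For $m=1$, the parameter with multiplier $\mu$ is $(2-\lambda-\lambda\mu)/\sqrt{1-\lambda\mu}$. In particular $b(-\theta)=\infty$.

(b) Let $\nu$ have denominator $q$, with $q=1$ for $\nu=0$. The least iterate of $f_{b(\nu)}$ with a multiple fixed point is $n=mq$. The parabolic cycle accounts for more than $m$ fixed points of this iterate, counted with multiplicity.

If no periodic parameter chain landed at $b(\nu)$, Proposition 4.2(b) would give $2^n-m$ repelling fixed points of the same iterate. Together with $\infty$, the total would exceed $2^n+1$. So some periodic parameter chain lands at $b(\nu)$.

The corresponding ray of $M$ either lands on $\partial H$ or is separated from $H$ by a pair of rays landing on $\partial H$. In the second case, the separating pair of chains must land at $b(\nu)$ too. In either case $b(\nu)$ is the landing point of the chains belonging to some internal angle $\nu'$ of $H$. By Lemma 3.2, $\nu'$ has denominator $q$.

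The map $\nu\mapsto\nu'$ is injective and preserves denominators, so it is a bijection of $\mathbb Q/\mathbb Z$ fixing $0$. By planarity and Proposition 2.4 it preserves cyclic order. Hence it is the identity.

(c) Let $a\in\overline{W_H}$ be finite, non-captured and in no subwake. If a periodic parameter chain lands at $a$, then $a$ is on the boundary of $W_H$ or of a subwake, and (b) applies.

Otherwise, Proposition 4.2(b) and Lemma 3.3 give an equivariant bijection between the repelling periodic points of $f_a$ and those of $P_{c_H}$. Counting fixed points of iterates shows that $f_a$ has a non-repelling cycle of period $m$ other than $\infty$. For $m=1$ the formula in (a) finishes the proof. For $m\ge2$, the parameter $a$ lies in the closure of a hyperbolic component contained in the same wakes as $H^*$. This component is bounded, so it has a center, and by (a) it is $H^*$.

(d) An angle in $E\setminus\{\tau\}$ lies in the open interval of a subwake or outside the closed interval of $W_H$. For $m\ge2$ this follows from $(*)$, applied to the Cantor set of tuned angles. So every captured parameter has a neighborhood meeting only finitely many subwakes.

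Thus a limit point of the sets $\overline{W_{H,\nu_n}}$ is non-captured and lies in no subwake. By (c) it lies on $\partial H^*$. Take rationals $\nu^\pm$ on either side of $\nu$. The chains landing at $b(\nu^\pm)$, joined through $H^*$, confine the limit point to the arc between $b(\nu^-)$ and $b(\nu^+)$. Now let $\nu^\pm\to\nu$. ∎

## 5. The parapuzzle

We need two results on Siegel boundaries.

**Lemma 5.1** ([WYZZ], Main Lemma). *Let $f$ be a rational map with a fixed bounded type Siegel disk $D$ and postcritical set $\mathcal P$, such that $\mathcal P\setminus\partial D$ is at positive distance from $\partial D$. Let $V$ be a Jordan domain disjoint from $\overline D$ with $\emptyset\ne\overline V\cap\mathcal P\subset\partial D$. Then the diameters of the components of $f^{-n}(V)$ tend to zero uniformly.*

**Lemma 5.2** ([AL22, §4], [DLS20, §3]). *Two maps holomorphic near closed Siegel quasi-disks with the same bounded type rotation number, each having exactly one critical point there, which is simple, are quasiconformally conjugate near these closed disks.*

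### 5.1. Pieces and nests

Fix a subwake $W$ of the main cardioid, of internal angle $p/q$. Let $\mathcal O$ be the corresponding cycle of angles. For $a\in W$ these chains land at a repelling fixed point $\alpha$.

Let $X_0$ be the union of $\overline\Delta$ and the closed chains of $\mathcal O$, and put $X_n=P_\theta^{-n}(X_0)$. Define $X_n(a)$ in the same way for $f_a$. Let $\mathcal X_n=\Phi(X_n\setminus\Delta)$, where $\Phi$ is extended to landing points. The *puzzle pieces* of depth $n$ are the components of $\widehat{\mathbb C}\setminus X_n(a)$. The *parameter pieces* are the components of $W\setminus\mathcal X_n$.

Each piece has an *angle set*, which is a finite union of closed intervals. The pieces are Jordan domains. At depth $0$ this holds because the chains of $\mathcal O$ do not all start with the same drop. It persists under pullback because $f_a(1)$, whose angle is $\tau$, is not on the boundary of a piece containing $v_a$.

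By Lemma 4.1, the parameter pieces have the same angle sets as the Yoccoz pieces of the $p/q$-limb of $M$. The same lemma shows that $v_a\in X_n(a)$ exactly when $a\in\mathcal X_n$. Hence $X_{n+1}(a)$ moves holomorphically over each parameter piece $\mathcal U_n$ of depth $n$. Comparing with a Misiurewicz mating in $\mathcal U_n$, we obtain the following for $a\in\mathcal U_n$.

- Up to depth $n+1$, the puzzle of $f_a$ is isomorphic to that of the polynomials in the corresponding piece of $M$.
- The piece $U_n(a)$ containing $v_a$ has the same angle set $I_n$ as $\mathcal U_n$.
- The curves $\partial U_n(a)$ and $\partial\mathcal U_n$ are the images of the same arcs of $X_n$ under $h_a$ and $\Phi$.

A *nest* is a sequence $\mathcal U_0\supset\mathcal U_1\supset\cdots$ of parameter pieces. Put
$$Z=\bigcap_n\overline{\mathcal U_n},\qquad\Theta=\bigcap_n I_n.$$
The set $Z$ is a continuum. A point of $\mathcal X_m$ belongs to $Z$ exactly when one of its angles belongs to $\Theta$. The same holds for nests of dynamical pieces.

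A nest is *periodic* if there is $j\ge1$ with $2^jI_{n+j}=I_n$ for all $n$. It is *non-recurrent* if there is $m$ with $2^jI_{m+j}\ne I_m$ for all $j\ge1$.

By Yoccoz's theorem, the nest of $M$ corresponding to a periodic nest shrinks to a maximal small copy of $M$. Any other nest of $M$ shrinks to a point $c$. In that case the parameter rays with angles in $\Theta$ land at $c$, and the dynamical rays land at the critical value. Unless the critical orbit hits $\alpha$, all puzzle pieces of $P_c$ shrink to points.

**Lemma 5.3.** *For such a point $c$, no two rays of $P_c$ with distinct angles in $\mathcal C$ land together. Consequently $\Theta$ contains at most one angle of $E$.*

*Proof.* Suppose that $s\ne s'$ in $\mathcal C$ land together. If $z(s)\ne z(s')$, some iterate of the rotation carries this pair to a pair linked with it. Then all four rays land together, at a periodic point. This is impossible, since all cycles are repelling and $s$ is irrational.

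If $z(s)=z(s')$, the pair eventually maps to $\tau/2,(\tau+1)/2$. These rays must land at the critical point, so the ray $\tau$ lands at $c$. This is impossible, since $\tau$ lies in no wake.

Finally, two angles of $\Theta\cap E$ would eventually enter $\mathcal C$, and so would eventually coincide. This would make the critical point periodic. ∎

### 5.2. Non-periodic nests

**Proposition 5.4.** *If the nest is not periodic, then $Z$ is a point.*

*Proof.* If $\Theta$ misses $\mathcal C$ but meets $E$ or an iterated preimage of $\mathcal O$, the nest is non-recurrent. Indeed, $I_m$ misses $\mathcal C\cup\mathcal O$ for large $m$, while all late images of the nest meet this set. So the following three cases suffice.

**Case 1: the nest is non-recurrent.** Take $m$ as in the definition. For $n\ge m$, the piece with angle set $I_n$ is obtained from a piece of depth $m$ by pulling back through pieces outside $U_m(a)$. This pullback is univalent for every $a\in\mathcal U_m$. So $U_n(a)$ is defined, and its boundary moves holomorphically, over all of $\mathcal U_m$.

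Choose a Misiurewicz mating in $\mathcal U_m$ whose free critical orbit avoids $\alpha$. Cut each of its pieces of depth $m$ into finitely many Jordan domains: small disks around the free postcritical points, and domains whose closures meet the postcritical set at most in $\partial\Delta_a$. The shrinking lemma and Lemma 5.1 show that $U_n$ shrinks to a point for this parameter.

By the $\lambda$-lemma, $U_n(a)$ shrinks to a point $y(a)$ for all $a\in\mathcal U_m$, and $y$ is holomorphic. On $Z\cap\mathcal U_m$ we have $v_a=y(a)$. This is not an identity, since $y(a)$ never lies in an open drop. So $Z\cap\mathcal U_m$ is countable. By Lemma 5.3, $Z\cap\partial\mathcal U_m$ is finite. A countable continuum is a point.

**Case 2: the nest is recurrent, and $\Theta$ misses $E$ and the preimages of $\mathcal O$.** Then $Z\subset\mathcal U_n$ for all $n$. Fix $a_0\in Z$ and write $f=f_{a_0}$.

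There is a piece $Q\ni-1$, of some depth $D$, whose closure misses $X_0(a_0)$. By recurrence there are arbitrarily deep pullbacks $V_0\ni-1$ of $Q$. Since the nest is not periodic, we can choose one, of depth $d$, to which all return times are at least $D$. A return domain with return time $r$ has closure disjoint from $X_{d+r-D}(a_0)\supset X_d(a_0)$. So every return domain is compactly contained in $V_0$.

Let $F$ be the first return map to $V_0$. Let $V_n$ be the component of $F^{-n}(V_0)$ containing $-1$, and put $A_n=V_n\setminus\overline{V_{n+1}}$. These annuli are non-degenerate. The map $F$ has a single critical point, which is simple, and its critical tableau is recurrent and not periodic. The Branner–Hubbard–Yoccoz lemma on children [Mil00b, §1] gives a set $\mathcal N$ of indices such that $F^n:A_n\to A_0$ is an unbranched covering of degree $d_n$ for $n\in\mathcal N$, and
$$\sum_{n\in\mathcal N}1/d_n=\infty.$$

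Let $\mathcal V_n$ be the parameter piece corresponding to $f(V_n)$. The description of the boundaries in §5.1 gives $\overline{\mathcal V_{n+1}}\subset\mathcal V_n$. Over $\mathcal V_1$, extend the motion of $\partial V_0\cup\partial V_1\cup\{\infty\}$ to a holomorphic motion $k_a$ of the sphere, based at $a_0$. It is $K$-quasiconformal over $\overline{\mathcal V_2}$ for some $K$.

For $n\in\mathcal N$ with $n\ge2$, write $F^n=f^{N+1}$ on $V_n$, and put
$$\eta(a)=k_a^{-1}\big(f_a^N(v_a)\big).$$
This map is $K$-quasiregular on $\mathcal V_n$ [DH85, Ch. IV]. It omits $\infty$, because $\mathcal V_n$ misses $\mathcal T_N$. At a boundary parameter $a=\Phi(y)$ we have $f_a^N(v_a)=h_a(P_\theta^N(y))$. Hence $\eta$ maps $\partial\mathcal V_n$ to $\partial V_0$ and $\partial\mathcal V_{n+1}$ to $\partial V_1$, both with degree $d_n/2$.

By the argument principle, $\eta:\mathcal V_n\setminus\overline{\mathcal V_{n+1}}\to A_0$ is proper of that degree. Therefore
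$$\operatorname{mod}(\mathcal V_n\setminus\overline{\mathcal V_{n+1}})\ge\frac{2\operatorname{mod}A_0}{Kd_n}.$$
The sum of these moduli diverges, so $Z$ is a point.

**Case 3: $\Theta$ contains an angle $s_0\in\mathcal C$.** Suppose that $Z$ is not a point. By Lemma 5.3 it contains a non-captured parameter $a$ lying in every $\mathcal U_n$. The puzzle of $f=f_a$ is isomorphic to that of $P_c$ at every depth.

For $s\in\mathcal C$, let $Y(s)$ be the intersection of the closed puzzle pieces whose angle sets contain $s$. It is a non-separating continuum that misses all open drops, and $f(Y(s))=Y(2s)$. By Lemma 5.3, it meets $\overline{\Delta_a}$ only at its *base point* $h_a(z(s))$. The set $Y(s_0)$ contains $v_a$, so it is non-degenerate. Put
$$X=\overline{\Delta_a}\cup\bigcup_{s\in\mathcal C}Y(s).$$
This is a forward invariant continuum. We obtain a contradiction in four steps.

**Step 1: $\Omega=\widehat{\mathbb C}\setminus X$ is connected.** Let $y\in Y(s)\cap Y(s')$ with $s\ne s'$. The two nests are distinct, so $y$ is a root with one angle in each of them. Iterate until $y$ reaches the critical point $1$. By Lemma 5.3, the images of $s,s'$ are then the two angles of $\omega$. Hence $z(s)=z(s')$, and $y$ has the same generation as this point.

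If $y$ were not the common base point, an iterate of $f$ would identify these two points. Both nests would then pass through $-1$ before that iterate. This would put two distinct angles of $\mathcal C$ in the nest of $v_a$, contrary to Lemma 5.3.

So the sets $Y(s)$ meet only at common base points. Collapsing each to its base point gives a continuous map $X\to\overline{\Delta_a}$ whose fibers are non-separating continua. By the Vietoris–Begle theorem and Alexander duality, $\Omega$ is connected.

**Step 2: many of the $Y(s)$ are large.** Call a connected set *attached* if it is disjoint from $\overline{\Delta_a}$ and its closure meets $\partial\Delta_a$. There are $\delta>0$ and $\varepsilon_n\to0$ such that
$$V,V'\text{ attached},\quad\operatorname{diam}V\le\delta,\quad f^n(V')\subset V\quad\Longrightarrow\quad\operatorname{diam}V'\le\varepsilon_n.\tag{5.1}$$

For $P_\theta$ this follows by applying Lemma 5.1 to finitely many half-disks along $\partial\Delta$. By decreasing $\delta$ we can also make the pullbacks of all orders as small as we wish. Since $a\notin\Gamma$, Lemma 5.2 applies to $f$ and $P_\theta$. Inductively, each successive pullback under $f$ stays in the domain of the conjugacy. This proves (5.1).

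For large $j$, the nests of the angles $2^{j+n}s_0$, $n\ge0$, do not contain $-1$. So $f^n$ is injective on the non-degenerate continuum $Y(2^js_0)$. Apply (5.1) to a component of this continuum minus its base point. It follows that $\operatorname{diam}Y(2^ns_0)>\delta$ for all large $n$. The base points of these sets are dense in $\partial\Delta_a$.

**Step 3: disjoint regions along the boundary.** Let $B_0,B_1,\dots$ be the drops attached to $\Delta_a$, with $f(B_{k+1})=B_k$. Choose an open outer collar $N$ of $\partial\Delta_a$ so thin that arcs in finitely many $B_k$ cut it into cells of diameter less than $\delta/10$.

The large sets $Y(s)$ from Step 2 cannot cross these arcs. So each of them contains a subcontinuum of diameter less than $\delta/5$ that joins its base point to the outer boundary of $N$.

Let $O_k$ be the component of $N\setminus X$ containing the end, at the root, of an internal radius of $B_k$. Since the base points are dense, the $O_k$ are pairwise disjoint attached sets of diameter at most $\delta$. In particular $\operatorname{area}O_k\to0$.

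Fix a thinner collar $N'$, at distance $r>0$ from the outer boundary of $N$. Let $O'_k$ be the pullback of $O_k$ under $f^\ell$ containing the end of the radius of $B_{k+\ell}$. By (5.1) we can fix $\ell$ so that $O'_k\subset N'$ for all $k$. Since $O'_k$ misses $X$,
$$O'_k\subset O_{k+\ell}\cap N'.$$

**Step 4: the Green function.** Let $G$ be the Green function of the simply connected domain $\Omega$ with pole at $0$. Put $u=\min(G,1)$, extended by zero on $X$. Since $f^{-1}(\Omega)\subset\Omega$, the function $G\circ f$ is at most the sum of the Green functions of $\Omega$ with poles at the two preimages of $0$. Harnack's inequality gives $u\circ f\le Cu$.

We may assume that $G<1$ on $N$. Then $u\cdot\mathbf 1_{O_k}$ is subharmonic on $N\cup\overline{\Delta_a}$. Put $m_k=\sup_{O_k}u\in(0,1]$. The sub-mean value inequality on disks of radius $r$ gives
$$m_k\le C^\ell\sup_{O'_k}u\le C^\ell\,\frac{\operatorname{area}O_{k+\ell}}{\pi r^2}\,m_{k+\ell}.$$
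So $m_{k+\ell}\ge2m_k$ for all large $k$. This contradicts $0<m_k\le1$. ∎

### 5.3. Periodic nests

Now let the nest be periodic, with period $j$. Let $M'$ be the corresponding copy, $H$ its main component, and $\chi:M'\to M$ its straightening homeomorphism. By $(*)$, $\Theta$ misses $E$, so $Z$ contains no captured parameter. Let $Z'=Z$ if $M'$ is primitive. If $M'$ is the satellite copy, let $Z'$ be $Z$ minus the root of $W$.

**Proposition 5.5.** *For $a\in Z'$, the map $g_a=f_a^j$ has a quadratic-like restriction with connected Julia set. Straightening extends to a homeomorphism $\chi^*:Z\to M$. For postcritically finite $c\in M'$ we have $\chi^*(a_c)=\chi(c)$.*

*Proof.* **Step 1: renormalization.** As for polynomials, there is $m$ such that $g_a:U_{m+j}(a)\to U_m(a)$ has degree two near $Z'$. In the satellite case we take $m=0$. In the primitive case we take $m$ so large that $\alpha\notin\overline{U_m(a)}$. Let $K_a$ be the set of points whose $g_a$-orbit stays in $\overline{U_{m+j}(a)}$. Then $a\in Z'$ exactly when $v_a\in K_a$, and in that case $K_a$ is a non-separating continuum.

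The set $K_a$ misses all preimages of $\overline{\Delta_a}$, because orbits on $\partial\Delta_a$ are dense and $f_a(1)\notin\overline{U_m(a)}$. So $K_a$ meets $\partial U_{m+j}(a)$ only in the satellite case, and only at the two preimages of $\alpha$. There $g_a$ maps one piece locally onto the other, and points near $\alpha$ outside the piece are repelled away from $K_a$. Thus, in a small neighborhood of $K_a$, every preimage of a point of $K_a$ lies in $K_a$, and every orbit that stays in the neighborhood lies in $K_a$.

Uniformize the complement of $K_a$. By reflection, $g_a$ induces an analytic covering of the circle of degree two. It has no non-repelling cycle, since such a cycle would attract points outside the circle. By Mañé's theorem [Mañ85] it is expanding. This gives the quadratic-like restriction.

The restriction persists for nearby parameters, and the same argument identifies its connectedness locus with $Z$ near $a$. By [DH85, Chs. II and IV], the straightening $\chi^*$ of this local family is continuous, and holomorphic on the interior of $Z$. Unless it is constant, it has isolated fibers over $M$, with positive local degrees. It is not constant near a point of $\partial Z\cap Z'$. Hence it is not constant on any component of the interior of $Z$ either.

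**Step 2: bijectivity.** By Proposition 4.3(a), the only preimage of $0$ is $a_{c_H}$, and its local degree is one. In the primitive case $Z'=Z$ is compact. The number of preimages, counted with local degree, is then constant on the connected set $M$. So $\chi^*$ is a homeomorphism.

In the satellite case $\chi^*$ omits $1/4$ on $Z'$, because $K_a$ contains the repelling fixed point $\alpha$. It maps $\overline{H^*}\setminus\{b(0)\}$ into the closed cardioid and preserves multipliers. By openness and Proposition 4.3(a), no other point maps to the closed cardioid.

The boundary of $W_{H,\nu}$ meets the continuum $Z$ only at $b(\nu)$. So $Z\cap\overline{W_{H,\nu}}$ is connected, and its image lies in the $\nu$-limb of $M$. Proposition 4.3(c),(d) and the shrinking of the limbs of $M$ now show that $\chi^*(a)\to1/4$ as $a\to b(0)$. Hence $\chi^*:Z'\to M\setminus\{1/4\}$ is proper. The target is connected, and the same count applies.

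**Step 3: postcritically finite parameters.** No ray landing on the small Julia set of $P_c$ has its angle in $E$. So the semi-conjugacy of Theorem 1.1 embeds the small filled Julia set in $K_{a_c}$. It is conformal in the interior, and it preserves cyclic orders because it is a limit of orientation-preserving homeomorphisms. The two renormalizations therefore have isomorphic Hubbard trees, and hence the same straightening. ∎

The gaps of $\Theta$ inside the wake of $H$ correspond to the dyadic tips of $M'$. A gap $J$ has *order* $k$ if the dyadic angle of its tip has denominator $2^k$. The part of $M$ in the wake of $J$ is a *decoration*. Every point of $M\setminus M'$ lies in a decoration or outside the wake of $H$.

**Theorem 5.6** (Petersen–Roesch [PR12]; for decorations also Dudko [Dud17]). *The diameters of the decorations of order $k$ tend to zero as $k\to\infty$. So do the diameters of the parts below potential $2^{-k}$ of the parameter rays with angles in $2^{-k}\mathbb Z$.*

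**Lemma 5.7.** *The diameters of the wakes $W(J)\subset\mathcal D$ tend to zero with the order of $J$.*

*Proof.* Otherwise some wakes $W(J_n)$, of orders $k_n\to\infty$, converge to a non-degenerate continuum. It lies in $Z$, since each $I_m$ contains all but finitely many gaps. Choose a point $a_1$ of this continuum that is neither the root nor a dyadic tip.

Consider the quadratic-like family $g_a$ on a small disk $\Lambda\ni a_1$. A tubing [DH85] gives external coordinates $\xi_a$, continuous in $a$, which conjugate $g_a$ to $z^2$ above the critical level. For $a\notin Z$ we have $B_M(\chi^*(a))=\xi_a(v_a)$, where $B_M$ uniformizes $\mathbb C\setminus M$.

Choose $k_0$ large and then $\Lambda$ small, so that the dynamical wakes of order at least $k_0$ lie in one deep puzzle piece inside the domain of $g_a$. We may assume that the wakes of order $k_0$ move holomorphically over $\Lambda$.

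Let $J$ have order $k_0$. The tip of $S_{a_1}(J)$ is a preimage of the $\beta$-fixed point of $g_{a_1}$, and it does not disconnect $K_{a_1}$. So the closure of this wake meets $K_{a_1}$ only at the tip. Near the tip, $g_a^{k_0}$ maps the wake onto a sector at $\beta$. This sector is covered by the successive local pullbacks of a compact set disjoint from $K_a$.

In the coordinate $\log\xi_a$ these pullbacks are divisions by $2$. Hence a branch of $\log\xi_a$, continuous in $a$, maps $S_a(J)$ into a fixed hyperbolic neighborhood of a segment $(0,1]+2\pi i r_J$ in the right half-plane, where $r_J\in2^{-k_0}\mathbb Z$. When $a\notin Z$, this holds at all points whose potential exceeds a fixed multiple of that of $v_a$.

Take arcs $A_n\subset W(J_n)$ in a compact subset of $\Lambda$, with diameters bounded below. For $a\in A_n$, Proposition 4.2 gives $v_a\in S_a(J_n)$. A dynamical wake with a short interval contains no pole, so it maps univalently onto the wake of the doubled interval. Therefore $g_a^{k_n-k_0}(v_a)\in S_a(J)$, for a gap $J$ of order $k_0$ that depends only on $n$.

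Since $A_n$ is connected, $\chi^*(A_n)$ lies within bounded hyperbolic distance, in $\mathbb C\setminus M$, of a single ray segment of order $k_n$ as in Theorem 5.6. So $\operatorname{diam}\chi^*(A_n)\to0$. Then $\chi^*$ is constant on a non-degenerate limit continuum of the $A_n$. This continuum lies in $Z$, which contradicts Proposition 5.5. ∎

## 6. The construction of $\Psi$ and ray equivalence

Define $\Psi$ as follows.

- On the closed main cardioid, $\Psi$ preserves the multiplier of the non-repelling fixed point.
- If a nest of $M$ shrinks to $c$, then $\Psi(c)$ is the point $Z$ of Proposition 5.4.
- On a maximal copy $M'$, put $\Psi=(\chi^*)^{-1}\circ\chi$.

These rules overlap only at the roots of limbs and at parameters whose critical orbit hits $\alpha$. There they all give the landing point of the corresponding parameter chains. By construction, $\Psi$ sends the part of $M$ in each closed Yoccoz piece into the corresponding closed parameter piece.

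**Lemma 6.1.** *$\Psi$ is continuous.*

*Proof.* Let $c_n\to c$ and $\Psi(c_n)\to a$. We show that $a=\Psi(c)$, passing to subsequences as needed. This is clear if the $c_n$ lie in the closed cardioid. If they lie in distinct limbs, it follows from Proposition 4.3(d).

Suppose they lie in one limb. By a diagonal argument there is a nest each of whose closed pieces in $M$ contains all but finitely many $c_n$. Then $a\in Z$, which settles the non-periodic case. In the periodic case $c\in M'$, and by Proposition 5.5 we may assume that $c_n\notin M'$.

Each $c_n$ is then cut off from $M'$ by a pair of rays landing at a point $r_n$, which is the root or a dyadic tip. The corresponding chains land at $\Psi(r_n)$. Deep pieces containing $c_n$ lie on one side of this pair, so $\Psi(c_n)$ lies in the closure of the corresponding side in $\mathcal D$.

If $r_n=r$ is constant, then $c=r$. The two chains meet $Z$ only at $\Psi(r)$. The set $Z\setminus\{\Psi(r)\}$ is connected, because it is homeomorphic to $M'\setminus\{r\}$. So it lies entirely on the other side, and $a=\Psi(r)$.

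If the $r_n$ are distinct, Theorem 5.6 gives $r_n\to c$. Hence $\Psi(r_n)\to\Psi(c)$, and Lemma 5.7 gives $a=\Psi(c)$. ∎

*Proof of the Main Theorem.* The assertions about $\mathcal D$ and $\Phi$ are Proposition 2.4, and continuity of $\Psi$ is Lemma 6.1.

(b) An angle $s\in E\setminus\{\tau\}$ belongs to a unique nest, which is not periodic by $(*)$. The parameter ray of angle $s$ lands at the point $c(s)$ to which the nest of $M$ shrinks. Since $\Phi(z(s))\in Z$, we get $\Psi(c(s))=\Phi(z(s))$. For $s=\tau$ both sides are $\infty$.

(a) By construction $\Psi(M)$ misses the open parameter drops. By (b) it contains their boundaries and $\Gamma\cup\{\infty\}$. By Proposition 4.3(c), any other parameter lies in the image of the closed cardioid or in one of the wakes $W$. In the second case it belongs to the set $Z$ of some nest, and $Z\subset\Psi(M)$.

(c) The map $\Psi$ is injective on the closed cardioid and on each maximal copy. The image of the closed cardioid meets a closed wake only at its root. The sets $Z$ of two different nests can meet only on some $\mathcal X_n$, at a point with an angle in each nest.

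If this is the landing point of rational chains, the corresponding rays of $M$ land together, so it has just one preimage. Otherwise it is $\Phi(z(s))=\Phi(z(s'))$ for a Siegel pair, and its preimages are $c(s)$ and $c(s')$. Conversely, these two points have the same image by (b), and they are distinct by Lemma 5.3.

(d) Conformality follows from Proposition 4.3(a) on the cardioid, and from the holomorphy of $\chi$ and $\chi^*$ on the other interior components. For postcritically finite $c$ in a limb, $a_c$ and $c$ lie in corresponding closed pieces. So $\Psi(c)=a_c$ by Propositions 5.4 and 5.5. The case $c=0$ is immediate. ∎

*Proof of Corollary 1.2.* Misiurewicz points are dense in $\partial M$, and their images are landing points of parameter chains. So $\Psi(\partial M)$ lies in the closure of the union of the parameter drops. By Proposition 4.3 and straightening, $\Psi$ maps the hyperbolic components of $M$ onto the components where $-1$ is attracted to a cycle. The complement of the closure of the set in question is therefore the image of the non-hyperbolic interior of $M$. ∎

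*Proof of Corollary 1.3.* If $M$ is locally connected, then $c(t)$ is defined and continuous for all $t$. By (b), the formula $\Phi(z(t))=\Psi(c(t))$ extends $\Phi$ continuously to $J(P_\theta)$. The drops of $P_\theta$ shrink, and each $\Phi(B)$ is the Jordan domain in $\mathcal D$ bounded by $\Phi(\partial B)$. So the extension is continuous on $K(P_\theta)\setminus\Delta$. By (a) and (c), the induced map from the compact quotient to $\mathcal D$ is a continuous bijection, hence a homeomorphism. ∎
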